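\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\dR{{\mathbb R}}
\def\dZ{{\mathbb Z}}
\def\cE{{\mathcal E}}
\def\cK{{\mathcal K}}
\def\cW{{\mathcal W}}
\def\bH{{\mathbf H}}
\def\RE{{\rm Re\,}}
\def\f{\varphi}
\def\e{\varepsilon}
\def\av#1{\langle #1\rangle}

\keywords{Positive real function, passive network, shorted operator,
Bott--Duffin synthesis, Darlington representation}
\subjclass[2020]{Primary 94C05; Secondary 47A48, 47A64, 93B15}

\begin{document}
\title[Transformerless synthesis of polynomial size]
{Transformerless synthesis of positive real functions with polynomially
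many elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the realization of a rational positive real function of degree
$n$ as the impedance of a network of resistors, inductors and capacitors,
without transformers. The procedure of Bott and Duffin solves this problem
with a number of elements of order $2^{n/2}$. We prove that
$O((n\log n)^4)$ elements always suffice. Nothing is assumed about the
location of the zeros and poles, and the real part may vanish on the
imaginary axis. By means of shorted operators, the transformers in the
Darlington representation are removed at the cost of one extra inductor and
one extra capacitor across the terminals. We estimate this cost and
decompose an arbitrary impedance into summands each of which can bear it.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The equations
\[
\sum_{e=\{j,k\}}y_e(s)(v_j-v_k)=I_j,\qquad
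y_e(s)\in\{g_e,\ g_e/s,\ g_es\},\quad g_e>0,
\]
relate the potentials $v_j$ to the external currents $I_j$ at the vertices
of an \textit{RLC network}. Here $e$ runs through the edges at $j$ of a
finite graph. The edges are called \textit{elements}, and the three forms of
$y_e$ correspond to a resistor, an inductor and a capacitor. Two vertices are
distinguished as terminals. The ratio of the current through the terminals
to the voltage between them is the \textit{admittance} $Y(s)$, and $Z=1/Y$
is the \textit{impedance}. If $Y\ne0$, both functions are \textit{positive
real}: they are real rational functions with nonnegative real part for
$\RE s>0$.

Let $\cE(Y)$ be the least number of elements in an RLC network with
admittance $Y$. Let $\cE_n$ be the supremum of $\cE(Y)$ over the positive
real functions of degree at most $n$.

O.~Brune \cite{Br} and S.~Darlington \cite{Da} realized every positive real
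function of degree $n$ with $O(n)$ elements, but their networks contain
transformers. R.~Bott and R.J.~Duffin showed that transformers are not
needed.

\begin{theorem}[\cite{BD}]\label{BDT}
$\cE_n=O(2^{n/2})$.
\end{theorem}

Their proof iterates the transformation of P.I.~Richards \cite{Ri}, which in
the unit disk is the passage from a Schur function to its first Schur
iterate. One cycle lowers the degree by two and calls for two new networks.
F.M.~Reza \cite{Re}, R.H.~Pantell \cite{Pa}, and A.~Fialkow and I.~Gerst
\cite{FG} saved one reactive element per cycle, but kept the doubling.
F.~Miyata \cite{Mi} and E.S.~Kuh \cite{Ku} proposed to split the real part of
the impedance into terms realizable by ladder networks. This is economical
for some functions, but it has not given a bound in terms of $n$ alone.

The question of how many elements are really necessary was taken up again by
R.E.~Kalman \cite{Ka}; see \cite{MS} for its history. T.H.~Hughes and
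M.C.~Smith \cite{HS} proved that the Bott--Duffin networks are minimal, among
series-parallel networks, for biquadratic functions whose real part vanishes
at a finite nonzero frequency (minimum functions). T.H.~Hughes \cite{Hu}
proved that for certain functions the networks of \cite{Re,Pa,FG} have the
fewest reactive elements among all RLC networks. These results show that the
doubling cannot be improved in its first cycle. They leave open whether
$\cE_n$ grows exponentially, and to our knowledge no bound of the form
$2^{o(n)}$ has been obtained. In this paper we show that the growth is
polynomial.

\begin{theorem}\label{MAIN}
There is an absolute constant $C$ such that every positive real function of
degree at most $n$, $n\ge2$, is the impedance of an RLC network with at most
$C(n\log n)^4$ elements.
\end{theorem}

Our point of view resembles that of the paper \cite{Ar} of Yu.~Arlinski\u{\i}. There
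the Kalman--Yakubovich--Popov inequality is written in terms of shorted
operators, and the Riccati equation appears as the extremal case, in which a
short vanishes. The elementary blocks of the Darlington representation are
extremal in the same sense: their shorts to the input are zero. This is why
they need transformers. If a positive short is allowed, a block can be built
from positive elements. These shorts add up to one inductor and one capacitor
across the terminals, which we call the \textit{excess}. The problem is then
to estimate the excess and to pay for it.

The following tools are used.
\begin{enumerate}
\item The shorted operator of M.G.~Kre\u{\i}n \cite{Kr}, interpreted for
networks by W.N.~Anderson and G.E.~Trapp \cite{AT}.
\item The Darlington representation \cite{Da}, and the idea of splitting the
real part \cite{Mi,Ku}.
\item The reproducing kernels of spaces of rational functions with prescribed
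poles \cite{dB,Wa}.
\item D.J.~Newman's rational approximation of a step \cite{Ne}.
\end{enumerate}
We prove that
\begin{enumerate}
\def\labelenumi{\rm(\roman{enumi})}
\item for a positive real function $Y$ of degree $d$, the function
$Y(s)+Cd^2Y(1)(s+1/s)$ is realizable with $O(d^2)$ elements;
\item consequently, an impedance which is close in a suitable sense to that
of a parallel RLC circuit is realizable with $O(d^2)$ elements;
\item every impedance of degree $n$ is a limit of sums of $O((n\log n)^2)$
such impedances, each of degree $O(n\log n)$.
\end{enumerate}

Throughout, $\omega\ge0$ denotes the frequency and $x=\omega^2$. The symbols
$O(\cdot)$, $\lesssim$, $\gtrsim$, $\asymp$ and the letter $C$ refer to
absolute constants. A real polynomial is called \textit{Hurwitz} if its zeros
lie in the open left half-plane. A \textit{reactance function} is an odd
positive real function. By Foster's partial fraction expansion \cite{Fo}, a
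reactance function of degree $d$ is realizable with $d$ elements.

\section{Shorted operators and networks}
The short $S_\cK$ of a nonnegative operator $S$ to a subspace $\cK$ is
defined by
\[
(S_\cK f,f)=\inf\{(S(f+g),f+g):\ g\perp\cK\}.
\]
For one-dimensional $\cK$ we regard it as a number. By the Dirichlet
principle, the admittance of a network with terminals $b',b''$ is the short
of its energy form: for $s>0$
\begin{equation}\label{DIR}
Y(s)=\min\Big\{\sum_{e=\{j,k\}}y_e(s)(v_j-v_k)^2:\ v_{b'}-v_{b''}=1\Big\}.
\end{equation}
Admittances add under parallel connection, and impedances add under series
connection. The number $\cE(Y)$ does not change if $Y(s)$ is replaced by
$cY(\sigma s)$, where $c,\sigma>0$, or by $Y(1/s)$.

A \textit{signed network} is a quadratic form in real variables
$v_0,\dots,v_r$ given as a sum of terms (elements) of the form
$y_e(s)v_j^2$ or $y_e(s)(v_j\pm v_k)^2$, $j\ne k$. Its admittance is the
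minimum of the form for $v_0=1$. The next statement is the classical passage
to a balanced network; cf.\ \cite{Gr}.

\begin{proposition}\label{SIGN}
If $Y$ is the admittance of a signed network with $N$ elements, then
$\cE(Y)\le2N$.
\end{proposition}
\begin{proof}
Take two vertices $j^+,j^-$ for each variable, with terminals $0^+,0^-$. For
a term $y_ev_j^2$ join $j^+$ to $j^-$ by an element $y_e$. For a term
$y_e(v_j-v_k)^2$ join $j^+$ to $k^+$ and $j^-$ to $k^-$ by elements $2y_e$.
For a term $y_e(v_j+v_k)^2$ do the same with $k^+$ and $k^-$ interchanged.
The energy and the constraint in \eqref{DIR} are invariant under the
involution $u(j^\pm)\mapsto-u(j^\mp)$. By convexity, the minimum is attained
at a potential of the form $u(j^\pm)=\pm v_j/2$. The energy of such a
potential is the given form.
\end{proof}

\begin{proposition}\label{CLOSED}
If $\cE(Y_k)\le N$ and $Y_k(s)\to Y(s)<\infty$ for all $s>0$, then
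$\cE(Y)\le N$.
\end{proposition}
\begin{proof}
Passing to a subsequence, we may assume that the graph and the types of the
elements are fixed and that each $g_e$ converges in $[0,\infty]$. Delete the
edges with limit $0$ and contract those with limit $\infty$. Fix $s>0$. The
minimizers in \eqref{DIR} may be taken with values in $[0,1]$. Their energies
are bounded, so any limit point is constant along the contracted edges. Hence
the terminals remain distinct, and the admittance $Y_*$ of the new network
satisfies $Y_*(s)\le Y(s)$. Using a minimizer for the new network as a test
potential, we get $Y(s)\le Y_*(s)$.
\end{proof}

\section{The Darlington representation and its excess}
A \textit{density} is a real rational function $G$ of $x=\omega^2$ which is
nonnegative and bounded for $\omega\ge0$. We write it as $G(\omega)$, and
$\deg G$ is its degree in $x$. Put
\[
(\bH G)(s)=\frac2\pi\int_0^\infty\frac{s\,G(\omega)}{s^2+\omega^2}\,d\omega,
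\qquad \av G=(\bH G)(1).
\]
We recall three standard facts \cite{Gu}.
\begin{enumerate}
\item $\bH G$ is the unique real rational function which is holomorphic in
the closed right half-plane and at infinity and has real part $G(\omega)$ at
$s=i\omega$. Its degree is $\deg G$.
\item A positive real function of degree at most $d$ is the sum of a
reactance function and a function $\bH G$, both of degree at most $d$.
\item $G(\omega)=|F_0(i\omega)/q_0(i\omega)|^2$, where $q_0$ is Hurwitz of
degree $\deg G$, and $F_0$ is a real polynomial with $\deg F_0\le\deg q_0$.
If $G>0$ on $[0,\infty]$, then $F_0$ can be taken Hurwitz.
\end{enumerate}

Call a pair of real polynomials $(F,q)$ \textit{admissible} if $q$ is
Hurwitz, $\deg q\ge1$, $\deg F\le\deg q$, and $F$ is even or odd. Its density
is $G=|F(i\omega)/q(i\omega)|^2$. Write $q=q_1+q_2$, where $q_1$ has the
parity of $F$ and $q_2$ has the opposite parity. By the Hermite--Biehler
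theorem, $q_1/q_2$ is a reactance function and $q_2$ has simple zeros. Hence
\[
y_{22}:=\frac{q_1}{q_2}=\sum_kc_k\chi_k,\qquad
y_{12}:=\frac F{q_2}=\sum_kc_k\rho_k\chi_k,\qquad c_k>0,
\]
where $\chi_k(s)=s/(s^2+\omega_k^2)$ for $0\le\omega_k<\infty$ and
$\chi_k(s)=s$ for $\omega_k=\infty$. We call the $\omega_k$ the
\textit{nodes}. There are $O(\deg q)$ of them. The numbers
$\rho_k=(F/q_1)(i\omega_k)$ are real, and
\[
\rho_k^2=G(\omega_k).
\]
Finally, put $y_{11}=\sum_kc_k\rho_k^2\chi_k$.

\begin{proposition}[\cite{Da}]\label{DARL}
For an admissible pair
\[
\bH G=y_{11}-\frac{y_{12}^2}{1+y_{22}}.
\]
\end{proposition}
\begin{proof}
The function $1+y_{22}=q/q_2$ has no zeros in the closed right half-plane or
at infinity. At a node it has a simple pole, while
$y_{11}(1+y_{22})-y_{12}^2$ has at most a simple pole. So the right-hand side
is holomorphic in the closed right half-plane and at infinity. On the
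imaginary axis the $y_{jk}$ are purely imaginary, and its real part equals
$|y_{12}|^2/|1+y_{22}|^2=G$.
\end{proof}

Thus for every $\lambda>0$ the function $\bH G$ is the short to the variable
$v_0$ of the form
\begin{equation}\label{FORM}
\lambda^2v^2+\sum_kc_k\chi_k(s)(\lambda v+\rho_kv_0)^2 .
\end{equation}
Each block $(\lambda v+\rho_kv_0)^2$ has zero short. It is a signed element
only if $|\rho_k|\in\{0,\lambda\}$. We replace it by means of the identity
\begin{equation}\label{TAP}
t(w\pm v_0)^2+(1-t)w^2=(w\pm tv_0)^2+t(1-t)v_0^2,\qquad 0\le t\le1 .
\end{equation}
The left-hand side consists of signed elements, and its short is $t(1-t)$.

\begin{theorem}\label{DIV}
Let $(F,q)$ be admissible, and let $\lambda>0$, $\lambda\ge\max|\rho_k|$. For
each node $0<\omega_k<\infty$ choose $B_k=1/s$ or $B_k=s/\omega_k^2$. For
$\omega_k\in\{0,\infty\}$ put $B_k=\chi_k$. Then
\[
\cE\Big(\bH G+\sum_kc_k|\rho_k|(\lambda-|\rho_k|)B_k\Big)\lesssim\deg q .
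\]
\end{theorem}
\begin{proof}
Let $t_k=|\rho_k|/\lambda$, and choose $\e_k=\pm1$ with
$\rho_k=\e_k|\rho_k|$. For $0<\omega_k<\infty$ let $A_k$ be that one of the
functions $1/s$, $s/\omega_k^2$ which was not chosen, so that
$A_k^{-1}+B_k^{-1}=\chi_k^{-1}$. Introduce a new variable $w_k$ and the
elements
\[
\lambda^2c_k\big[A_k(v-w_k)^2+t_kB_k(w_k+\e_kv_0)^2+(1-t_k)B_kw_k^2\big].
\]
For $\omega_k\in\{0,\infty\}$ put $w_k=v$ and omit the first term. By
\eqref{TAP}, elimination of $w_k$ gives in all cases
\[
c_k\chi_k(\lambda v+\rho_kv_0)^2+c_k|\rho_k|(\lambda-|\rho_k|)B_kv_0^2 .
\]
Sum over $k$ and add the resistor $\lambda^2v^2$. It remains to compare with
\eqref{FORM} and to apply Proposition \ref{SIGN}.
\end{proof}

\begin{example}
Let $F=1+s^2/4$, $q=(1+s)^2$ and $\lambda=1$. The nodes are $0$ and $\infty$.
Both have $c_k=1/2$, and the numbers $\rho_k$ are $1$ and $1/4$. The function
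\[
\bH G=\frac{2s^2+9s+32}{32(s+1)^2}
\]
is a minimum function, with real part vanishing at $\omega=2$. The
construction realizes $\bH G+3s/32$ by four elements.
\end{example}

We say that a density $G$ is \textit{realizable with excess $\kappa$ and $N$
elements} if
\[
\cE\big(\bH G+\kappa(s+1/s)\big)\le N .
\]
Excesses and numbers of elements add when densities are added. The
coefficients of $s$ and $1/s$ can be increased at the cost of two elements.

\begin{corollary}\label{BOUNDED}
Let $d\ge1$, $\deg G\le d$ and $G\le\gamma$, where $\gamma>0$ is a constant.
Then $G$ is realizable with excess $2(\gamma-\av G)$ and $O(d)$ elements.
\end{corollary}
\begin{proof}
By Proposition \ref{CLOSED} we may replace $G$ by $(1-\e)G+\e\gamma$. So let
$G=|F_0/q_0|^2$ with $F_0$ Hurwitz. The pair
\[
F=F_0(s)F_0(-s)(1-s^2),\qquad q=q_0(s)F_0(s)(1+s)^2
\]
is admissible and has density $G$. Since $q(-1)=0=F(1)$, we have
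$y_{22}(1)=1$, $y_{12}(1)=0$ and $y_{11}(1)=\av G$. Take
$\lambda=\sqrt\gamma$, and choose $B_k=1/s$ exactly when $\omega_k\le1$. Then
the coefficient of $s$ or $1/s$ in $B_k$ is at most $2\chi_k(1)$. As
$|\rho_k|(\lambda-|\rho_k|)\le\gamma-\rho_k^2$, the excess is at most
\[
2\sum_kc_k\chi_k(1)(\gamma-\rho_k^2)=2(\gamma-\av G).\qedhere
\]
\end{proof}

\section{Estimates of the excess}
For a Hurwitz polynomial $q$ with $q(0)>0$ let $\f(t)=\arg q(it)$,
$t\in\dR$, be the continuous branch with $\f(0)=0$. It is odd, and $\f'$ is
the sum of the positive terms $|\RE p|/|it-p|^2$ over the zeros $p$ of $q$.
The reproducing property of the kernel of the de Branges space of $q$
\cite{dB} reads
\[
\int_\dR\frac{\sin(\f(t)-\f(a))}{t-a}\,\frac{\sin(\f(t)-\f(b))}{t-b}\,dt
=\pi\,\frac{\sin(\f(a)-\f(b))}{a-b},
\]
where the right-hand side is $\pi\f'(a)$ for $a=b$. In particular,
\begin{equation}\label{KER}
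|\sin(\f(a)-\f(b))|\le|a-b|\sqrt{\f'(a)\f'(b)} .
\end{equation}
For an admissible pair, $y_{22}(i\omega)$ equals $-i\cot\f(\omega)$ or
$i\tan\f(\omega)$. Therefore every finite node satisfies
\begin{equation}\label{NODE}
2\f(\omega_k)\in\pi\dZ,\qquad c_k\le2/\f'(\omega_k).
\end{equation}

The next lemma adapts the usual kernel proof of Bernstein's inequality to the
pair of points $\pm\omega_k$.

\begin{lemma}\label{PAR}
Let $(F,q)$ be admissible and $\deg F<\deg q$. Then at every finite node
\[
c_k|\rho_k|\le4\sup_{\omega\ge0}\omega\sqrt{G(\omega)} .
\]
\end{lemma}
\begin{proof}
Put $f=F/q$ and $\theta=q/(q_1-q_2)$. Since $q_1-q_2=\pm q(-s)$, the
functions $f\theta$ and $f\theta^2$ are holomorphic in the closed left
half-plane. On the imaginary axis
\[
|1-\theta(it)|=2|\sin(\f(t)-\f(\omega_k))|=2|\sin(\f(t)-\f(-\omega_k))| .
\]
The function $\Psi=f(1-\theta)^2\chi_k$ has no poles on this axis and is
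$O(|s|^{-2})$ at infinity. Move the line of integration slightly to the left
and expand $(1-\theta)^2$. The two terms containing $\theta$ have zero
integral. To the right of the line, the only poles of $f\chi_k$ are
$\pm i\omega_k$, and the sum of the residues is $\rho_k$, because $F/q_1$ is
even. Hence, by the Cauchy--Schwarz inequality,
\[
2\pi|\rho_k|=\Big|\int_\dR\Psi(it)\,dt\Big|
\le\sup_t|tf(it)|\int_\dR\frac{|1-\theta(it)|^2\,dt}{|t^2-\omega_k^2|}
\le4\pi\f'(\omega_k)\sup_t|tf(it)| .
\]
Now use \eqref{NODE}.
\end{proof}

For $r>0$ and $0<u\le1$ put
\[
V_r(\omega)=\frac r{x+r^2},\qquad
W_{r,u}(\omega)=\frac{ur^3}{(x-r^2)^2+u^2r^4}.
\]
By an \textit{atom} we mean any of the densities $1$, $V_r(\omega)$,
$W_{r,u}(\omega)$, $V_r(1/\omega)$, $W_{r,u}(1/\omega)$. The integrals of
$V_r$ and $W_{r,u}$ over $(0,\infty)$ are $O(1)$, and $\av{\cdot}$ is
invariant under $\omega\mapsto1/\omega$. So every atom $U$ has
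$\av U\lesssim1$ and $\deg U\le2$.

\begin{proposition}\label{ATOM}
Let $d\ge1$, $\deg G\le d$ and $G\le mU$ for an atom $U$. Then $G$ is
realizable with excess $O(md)$ and $O(d)$ elements.
\end{proposition}
\begin{proof}
We may assume that $m=1$ and $G\ne0$. The case $U=1$ is contained in
Corollary \ref{BOUNDED}. Since $s\mapsto1/s$ corresponds to
$\omega\mapsto1/\omega$, it remains to consider $V_r$ and $W_{r,u}$. We show
that in these cases $\cE(\bH G+\alpha/s)\lesssim d$ for some
$\alpha\lesssim d$. This statement is invariant under the substitution
$G(\omega)\mapsto r^{-1}G(\omega/r)$, so let $r=1$.

Write $G=|F_0/q_0|^2$. Here $\deg F_0<\deg q_0$, because $G(\infty)=0$. Let
$p$ be a Hurwitz polynomial, to be chosen below, and put $q=q_0p$. The even
and odd parts of $F_0p$ form with $q$ two admissible pairs, whose densities
add up to $G$. We apply Theorem \ref{DIV} to each pair, with $B_k=1/s$ at all
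finite nodes. A node at infinity has $\rho_k=0$ and contributes nothing. So
it suffices to choose $\lambda$ such that $\lambda c_k|\rho_k|\le4$ at every
finite node.

Let $U=V_1$. Take $p=1$ and $\lambda=1$. The required inequality is Lemma
\ref{PAR}.

Let $U=W_{1,u}$. Take $\lambda=u^{-1/2}$ and
\[
p(s)=(1+s)\,s^{\deg q_0}q_0(1/s).
\]
Since $\lambda|\rho_k|\,|\omega_k^2-1|\le1$, it suffices to prove that
\begin{equation}\label{CK}
c_k\le4|\omega_k^2-1| .
\end{equation}
We have $\f=\psi+\arctan$, where $\psi$ is the phase of the Hurwitz
polynomial $q/(1+s)$. This polynomial is self-reciprocal and of even degree.
Hence for $\omega>0$
\[
\psi(\omega)+\psi(1/\omega)\in\pi\dZ,\qquad
\psi'(1/\omega)=\omega^2\psi'(\omega).
\]
At a node $\omega=\omega_k\in[1/2,2]$, relation \eqref{NODE} gives
\[
\psi(\omega)-\psi(1/\omega)\equiv2\psi(\omega)\equiv-2\arctan\omega
\pmod\pi .
\]
Applying \eqref{KER} to $\psi$ at the points $\omega$ and $1/\omega$, we get
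\[
\frac45\le\frac{2\omega}{1+\omega^2}\le|\omega^2-1|\,\psi'(\omega).
\]
Since $c_k\le2/\psi'(\omega)$, this proves \eqref{CK} for such nodes. For the
other finite nodes, $\f'(\omega)\ge1/(1+\omega^2)$ gives
$c_k\le2(1+\omega_k^2)\le4|\omega_k^2-1|$.
\end{proof}

\begin{proposition}\label{POINT}
If $\deg G\le d$, then $G\le C\av G\sum_jU_j$ for some $3d+1$ atoms $U_j$.
\end{proposition}
\begin{proof}
Let $G=|F_0/q_0|^2$, and let $p_1,p_2,\dots$ be the zeros of $q_0$. The
constant $1$ and the Takenaka--Malmquist functions
\[
\sqrt{|\RE p_j|}\;\frac{s-1}{s-p_j}\prod_{l<j}\frac{s+\bar p_l}{s-p_l}
\]
form an orthonormal basis of the space $\{F/q_0:\deg F\le\deg q_0\}$ with
respect to the measure $dt/\pi(1+t^2)$, $s=it$; see \cite{Wa}. By the
Cauchy--Schwarz inequality,
\[
G\le\av G\Big(1+\sum_jP_{p_j}\Big),\qquad
P_p(\omega)=\frac{(1+x)|\RE p|}{|i\omega-p|^2}.
\]
Let $r=|p|\le1$ and $u=|\RE p|/r$. Then
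$|i\omega-p|\ge\max(ur,|\omega-r|)$. For $\omega\ge2$ this gives
$P_p\lesssim1$. For $\omega\le2$ it gives $P_p\lesssim W_{r,u}$ if
$r/2\le\omega\le2r$, and $P_p\lesssim V_r$ otherwise. The case $|p|>1$
follows from the identity $P_p(\omega)=P_{1/\bar p}(1/\omega)$.
\end{proof}

\begin{theorem}\label{EXC}
Let $d\ge1$, $\deg G\le d$, and let $U_1,\dots,U_d$ be atoms. Suppose that
for some $\gamma\ge0$ and $m>0$
\[
G\le U:=\gamma+m\sum_{j=1}^dU_j,\qquad \gamma\le\av G+md .
\]
Then $G$ is realizable with excess $O(md^2)$ and $O(d^2)$ elements.
\end{theorem}
\begin{proof}
Put $G_0=\gamma G/U$ and $G_j=mU_jG/U$. These are densities of degree $O(d)$
with sum $G$, and $G_0\le\gamma$, $G_j\le mU_j$. Apply Proposition \ref{ATOM}
to $G_1,\dots,G_d$. If $\gamma>0$, apply Corollary \ref{BOUNDED} to $G_0$,
noting that
\[
\gamma-\av{G_0}\le\gamma-\av G+m\sum_j\av{U_j}\lesssim md.\qedhere
\]
\end{proof}

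Proposition \ref{POINT} and Theorem \ref{EXC} with $\gamma=0$ give the
following.

\begin{corollary}\label{COR1}
A density $G$ of degree at most $d$, $d\ge1$, is realizable with excess
$O(d^2\av G)$ and $O(d^2)$ elements.
\end{corollary}

\begin{corollary}\label{COR2}
Let $d\ge1$, $\deg G\le d$ and $0<r\le1/2$. Suppose that $Y=\bH G$ satisfies
$|Y(s)|\le1$ in the annulus $r\le|s|\le1/r$. Then $G$ is realizable with
excess $O(d^2r)$ and $O(d^2)$ elements.
\end{corollary}
\begin{proof}
The Laurent coefficients $a_k$ of $Y$ in the annulus are real, and
$|a_k|\le r^{|k|}$. Only the even ones contribute to
$G(\omega)=\RE Y(i\omega)$. Hence for $2r\le\omega\le1/(2r)$
\[
|G(\omega)-a_0|\lesssim r^2(x+1/x)\lesssim
r\big(V_r(\omega)+V_r(1/\omega)\big).
\]
The remaining frequencies have measure $O(r)$ with respect to
$d\omega/(1+x)$. Therefore $\gamma:=\max(a_0,0)\le\av G+O(r)$.

For $\omega\le2r$ we have $G\le5G_1$, where $G_1=r^2G/(x+r^2)$. Since
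$\av{G_1}\le rY(r)\le r$, Proposition \ref{POINT} bounds $G_1$ by $Cr$ times
a sum of $O(d)$ atoms. The range $\omega\ge1/(2r)$ is symmetric. So Theorem
\ref{EXC} applies with $m\asymp r$ and with $d$ replaced by a fixed multiple
of $d$.
\end{proof}

\section{Impedances close to a parallel circuit}
If an impedance vanishes at $0$ and at $\infty$, then the admittance has
poles at these points, and they can be used to pay for the excess. We
describe two situations in which the residues are large enough.

To a density $R$ we associate the measure $\frac2\pi R\,d\omega$. For a
measure $\nu$ on $(0,\infty)$ and $\sigma>0$ put
\[
\|\nu\|_\sigma=\int(1+\sigma^2/x)\,d\nu .
\]

\begin{proposition}\label{NARROW}
There is an absolute constant $c_0\in(0,1/10)$ with the following property.
Let $d\ge1$ and $\delta=c_0/d$. Let $R$ be a density of degree at most $d$
with $R(0)=R(\infty)=0$. Suppose that its measure is a sum $\nu'+\nu''$ of
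nonnegative measures, where $\nu'$ has mass $m>0$ and is carried by
$[\sigma e^{-2\delta},\sigma e^{2\delta}]$, and
$\|\nu''\|_\sigma\le\delta^2m$. Then $\bH R$ is the impedance of a network
with $O(d^2)$ elements.
\end{proposition}
\begin{proof}
By scaling, let $\sigma=m=1$. Put $\nu=\nu'+\nu''$, $Z=\bH R$,
$M_0=\int d\nu$ and $M_1=\int d\nu/x$. Then
\[
\frac1{Z(s)}=\frac s{M_0}+\frac1{M_1s}+Y_1(s),
\]
where $Y_1$ is positive real, of degree at most $d$. Let
$\xi=\int(x-1)\,d\nu'$. Since $x-1=O(\delta)$ on the support of $\nu'$, we
have
\begin{gather*}
M_0=1+O(\delta^2),\qquad M_1=1-\xi+O(\delta^2),\\
Z(1)=\int\frac{d\nu}{1+x}=\frac12-\frac\xi4+O(\delta^2).
\end{gather*}
Hence $Y_1(1)=(2+\xi)-1-(1+\xi)+O(\delta^2)=O(\delta^2)$.

The function $Y_1$ is the sum of a reactance function and a function $\bH G$
with $\av G\le Y_1(1)$. By Corollary \ref{COR1}, $G$ is realizable with
excess $O(c_0^2)$ and $O(d^2)$ elements. For small $c_0$ this excess is less
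than $1/M_0$ and $1/M_1$. So $1/Z$ is obtained by connecting one inductor,
one capacitor and the reactance function in parallel with that network.
\end{proof}

From now on $n$ is a sufficiently large integer and
\[
T=n^{10}.
\]
For $\Omega>0$ put $h_\Omega=\Omega^2/(\Omega^2+x)$. If $Z=\bH R$, then
\begin{equation}\label{RICH}
\bH(h_\Omega R)(s)=\frac{\Omega^2Z(s)-\Omega Z(\Omega)s}{\Omega^2-s^2}.
\end{equation}
Indeed, the right-hand side is holomorphic in the closed right half-plane and
at infinity, and it has the required real part. Its numerator is, up to a
constant factor, that of the Richards transform.

\begin{proposition}\label{PLAT}
Let $Z=\bH R$, where $\deg R\le n$ and $R>0$ on $(0,\infty)$. Let
$0<T^6a<b<\infty$. Suppose that for some $c>0$
\[
Z(s)=c\big(1+O(n(a/|s|+|s|/b))\big)\quad\text{for}\quad
\sqrt T\,a\le|s|\le b/\sqrt T .
\]
Put $w=h_{b/T}-h_{Ta}$. Then $\bH(wR)$ is the impedance of a network with
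$O(n^2)$ elements.
\end{proposition}
\begin{proof}
By scaling, let $c=1$, $Ta=\tau$ and $b/T=1/\tau$. Then $\tau<T^{-2}$. Put
$r=\tau/\sqrt T$, $Z_1=\bH(wR)$ and $Z_0=\bH w$. From \eqref{RICH},
\[
Z_0=\frac{(\tau^{-1}-\tau)s}{(s+\tau)(s+\tau^{-1})},\qquad
\frac1{Z_0}=\frac{\tau(s+1/s)+1+\tau^2}{1-\tau^2}.
\]
With $e=Z-1$, the same formula gives
\begin{equation}\label{DIFF}
Z_1-Z_0=\frac{-s^2(\tau^{-2}-\tau^2)\,e(s)}{(\tau^2-s^2)(\tau^{-2}-s^2)}
+\frac{s\,\tau e(\tau)}{\tau^2-s^2}
-\frac{s\,\tau^{-1}e(\tau^{-1})}{\tau^{-2}-s^2}.
\end{equation}
Here $|e(\tau^{\pm1})|\lesssim n/T$. On the circle $|s|=r$ we have
$|e(s)|\lesssim n/\sqrt T$ and $|Z_0|\asymp1/\sqrt T$. Hence on this circle
\begin{equation}\label{RATIO}
Z_1/Z_0=1+O(n/T).
\end{equation}
By the symmetry $s\mapsto1/s$, the same holds for $|s|=1/r$. In the annulus
$r\le|s|\le1/r$ the function $Z_1$ has at most simple poles at $-\tau$ and
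$-1/\tau$, and no others. So $Z_1/Z_0$ is holomorphic there, and
\eqref{RATIO} holds in the whole annulus.

Since $wR>0$ on $(0,\infty)$ and $w(0)=w(\infty)=0$, we have
\[
1/Z_1=\alpha/s+\beta s+\bH G,\qquad \deg G\le n+2 .
\]
Differentiating \eqref{DIFF} at $0$, and using the symmetry once more, we
find that $\alpha$ and $\beta$ are both equal to $\tau(1+O(n/T))$. In the
annulus, $|1/Z_0|\lesssim\sqrt T$ and $\tau(|s|+1/|s|)\lesssim\sqrt T$.
Therefore
\[
\bH G=1+O(n/\sqrt T)
\]
there. By Corollary \ref{COR2}, applied to $G/2$, the density $G$ is
realizable with $O(n^2)$ elements and excess $O(n^2r)=O(\tau n^{-3})$. This
is less than $\alpha$ and $\beta$.
\end{proof}

\section{Decomposition of an arbitrary impedance}
We need a partition of unity with sharp transitions and small degree. It is
built from Newman's polynomials \cite{Ne}.

\begin{lemma}\label{UNITY}
Let $0=t_0<t_1<\dots<t_M=\infty$, $M\ge2$, and $\delta,\eta\in(0,1/2)$. There
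are densities $w_1,\dots,w_M$ of degree
$O(\log M\log(1/\delta)\log(1/\eta))$ with $\sum_kw_k=1$ such that
\[
\begin{array}{ll}
w_k(\omega)\le\eta\,(t_k/\omega)^2&\text{for }\omega\ge t_ke^\delta,\\[2pt]
w_k(\omega)\le\eta\,(\omega/t_{k-1})^2&\text{for }
0<\omega\le t_{k-1}e^{-\delta}.
\end{array}
\]
\end{lemma}
\begin{proof}
Take the least positive integers $L,J$ with $2^{-L}\le\tanh\delta$ and
$9^{-J}\le\eta$. For $t>0$ put
\[
\xi=\frac{x-t^2}{x+t^2},\qquad p(\xi)=\prod_{l=0}^L(2^{-l}+\xi),\qquad
S_t=\frac{p(-\xi)^{2J}}{p(\xi)^{2J}+p(-\xi)^{2J}} .
\]
This is a density of degree at most $2J(L+1)$, and $0\le S_t\le1$. If
$\omega\ge te^\delta$, then $2^{-L}\le\xi\le1$. In this case all factors of
$p(-\xi)/p(\xi)$ have modulus at most $1$, the factor with $l=0$ equals
$t^2/x$, and a factor with $l\ge1$ and $2^{-l}\le\xi\le2^{1-l}$ has modulus
at most $1/3$. Hence $S_t\le\eta(t/\omega)^2$. By symmetry,
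$1-S_t\le\eta(\omega/t)^2$ for $\omega\le te^{-\delta}$.

Now bisect the list of intervals $(t_{k-1},t_k)$ repeatedly, starting with
the weight $1$. When a list is cut at $t_j$, multiply its weight by $S_{t_j}$
for the left half and by $1-S_{t_j}$ for the right half. The final weights
$w_k$ have sum $1$. Each is a product of $O(\log M)$ factors. These include
$S_{t_k}$ if $k<M$, and $1-S_{t_{k-1}}$ if $k>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
By Theorem \ref{BDT} it suffices to consider large $n$. A positive real
function $Z$ is the limit, as $\e\downarrow0$, of the functions
\[
Z_\e=\big((Z+\e)^{-1}+\e(s+1+1/s)\big)^{-1},\qquad \deg Z_\e\le\deg Z+2 .
\]
They are bounded in the right half-plane, vanish at $0$ and $\infty$, and
have positive real part at all other points of the imaginary axis. By
Proposition \ref{CLOSED} we may therefore assume that
\[
Z=\bH R,\qquad \deg R\le n,\qquad R>0\text{ on }(0,\infty),\qquad
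Z(0)=Z(\infty)=0 .
\]
We shall write $R$ as a sum of densities to which Propositions \ref{NARROW}
and \ref{PLAT} apply, and connect the corresponding networks in series.

\smallskip
\textit{Step 1. Gaps and plateaus.} List in increasing order the moduli of
the nonzero finite zeros and poles of $Z$. There are at most $2n$ of them.
Add $0$ and $\infty$ to the list, and call a pair $(a,b)$ of consecutive
entries a \textit{gap} if $b>T^6a$. Factoring $Z$, we obtain in each gap
\begin{equation}\label{GAP}
Z(s)=cs^j\big(1+O(n(a/|s|+|s|/b))\big),\qquad
\sqrt T\,a\le|s|\le b/\sqrt T .
\end{equation}
Since $Z$ is positive real, $c>0$ and $j\in\{-1,0,1\}$. Call the gap a
\textit{plateau} if $j=0$. The first and the last gap are not plateaus. For a
plateau put $\Omega_1=Ta$ and $\Omega_2=b/T$, and call
$(\Omega_1,\Omega_2)$ its \textit{core}. By \eqref{GAP}, $R\asymp c$ on
$[\Omega_1/2,2\Omega_2]$.

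Let $w$ be the sum of the weights $h_{\Omega_2}-h_{\Omega_1}$ over all
plateaus. By Proposition \ref{PLAT}, the impedance $\bH(wR)$ is realizable
with $O(n^3)$ elements.

Put $h_0=0$ and $h_\infty=1$. Then $1-w$ is the sum of the nonnegative
functions $h_\beta-h_\alpha$ over the intervals $[\alpha,\beta]$
complementary to the cores. Since $\beta\ge T^2\alpha$, we have
$h_\beta-h_\alpha\ge1/5$ on $[\alpha,\beta]$. So $R_*=(1-w)R$ is a density of
degree at most $5n$, and $R_*\ge R/5$ outside the cores. It remains to
realize $Z_*=\bH R_*$.

\smallskip
\textit{Step 2. The remainder is small in the gaps.} Let $\mu$ be the measure
of $R_*$. Put
\[
\Phi(\sigma)=\sigma Z_*(\sigma)=\int\frac{\sigma^2\,d\mu}{\sigma^2+x},\qquad
\ell(\nu)=\int\frac{d\nu(\omega)}{\Phi(\omega)} .
\]
We claim that for every gap
\begin{equation}\label{SMALL}
\ell\big(\mu|_{[T^2a,\,b/T^2]}\big)\lesssim1/T .
\end{equation}

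Suppose that the gap is a plateau. The contributions of
$[\Omega_1/2,\Omega_1]$ and $[\Omega_2,2\Omega_2]$ to the integral defining
$Z_*$ show that in the core
$Z_*(\omega)\gtrsim c(\Omega_1/\omega+\omega/\Omega_2)$. Also
$R_*(\omega)\lesssim c(\Omega_1^2/x+x/\Omega_2^2)$ there. Hence
\[
R_*(\omega)/Z_*(\omega)\lesssim\Omega_1/\omega+\omega/\Omega_2 .
\]
Integration against $d\omega/\omega$ gives \eqref{SMALL}.

Next, $Z_*(\sigma)\gtrsim Z(\sigma)$ for all $\sigma$ outside the cores.
Indeed, if $\sigma\le\Omega_1$, then the core $(\Omega_1,\Omega_2)$
contributes $O(c\sigma/\Omega_1)$ to the integral defining $Z(\sigma)$, and
$[\Omega_1/2,\Omega_1]$ contributes $\gtrsim c\sigma/\Omega_1$. If
$\sigma\ge\Omega_2$, the core contributes $O(c\Omega_2/\sigma)$, and
$[\Omega_2,2\Omega_2]$ contributes $\gtrsim c\Omega_2/\sigma$. These
auxiliary intervals are disjoint and lie outside the cores, where
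$R_*\ge R/5$.

In a gap with $j=\pm1$ the main term of \eqref{GAP} is purely imaginary for
$s=i\omega$. So on $[T^2a,b/T^2]$
\[
R_*(\omega)/Z_*(\omega)\lesssim R(\omega)/Z(\omega)\lesssim
n(a/\omega+\omega/b),
\]
and \eqref{SMALL} follows in this case too.

The function $\Phi(\sigma)$ increases and $\Phi(\sigma)/\sigma^2$ decreases.
Hence $\sigma^2/(\sigma^2+x)\le\Phi(\sigma)/\Phi(\omega)$, and for every
nonnegative measure $\nu$
\begin{equation}\label{ELL}
\int\frac{\sigma^2\,d\nu}{\sigma^2+x}\le\ell(\nu)\,\Phi(\sigma).
\end{equation}

\smallskip
\textit{Step 3. Partition into bands.} Let $\cW$ be the union of the
intervals $[T^{-3}z,T^3z]$, where $z$ runs through the moduli listed in Step
1, other than $0$ and $\infty$. The number $Q$ of octaves $[2^l,2^{l+1})$
which meet $\cW$ is $O(n\log n)$. Put
\[
d=Q+6n,\qquad \delta=c_0/d,\qquad \e=n^{-8},\qquad \eta=n^{-11}.
\]
Let $t_1<\dots<t_{M-1}$ be the points of $e^{\delta\dZ}\cap\cW$. Then
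$M\lesssim(n\log n)^2$. Take the weights $w_k$ of Lemma \ref{UNITY}. Their
degrees are $O(\log^3n)$.

Write $\nu_k=w_k\mu=\nu_k'+\nu_k''$, where $\nu_k'$ is the restriction of
$\nu_k$ to $[t_{k-1}e^{-\delta},t_ke^\delta]$. For all $t>0$ we have
\[
\mu((0,t])\le2\Phi(t),\qquad
\int_{[t,\infty)}(t/\omega)^2d\mu\le2\Phi(t).
\]
Together with Lemma \ref{UNITY} and the monotonicity properties of $\Phi$,
this gives $\ell(\nu_k'')\lesssim\eta$.

Call $k$ \textit{short} if $t_k=e^\delta t_{k-1}$, and \textit{long}
otherwise. For a short $k$ the same inequalities give
\begin{equation}\label{LEAK}
\|\nu_k''\|_{t_k}\lesssim\eta\,\Phi(t_k).
\end{equation}
There are $O(n)$ long indices. For each of them $\nu_k'$ is carried by one of
the intervals in \eqref{SMALL}, so that $\ell(\nu_k)\lesssim\e$.

For a short $k$ let $m_k$ be the mass of $\nu_k'$. Call $k$ \textit{heavy} if
it is short and $m_k\ge\e\Phi(t_k)$. Call all other indices, short or long,
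\textit{light}. Then
\begin{equation}\label{LIGHT}
\begin{array}{ll}
\ell(\nu_k)\lesssim\e&\text{for all light }k,\\[2pt]
\|\nu_k\|_{t_k}\lesssim\e\,\Phi(t_k)&\text{for short light }k,\\[2pt]
\|\nu_k''\|_{t_k}\lesssim n^{-3}m_k&\text{for heavy }k.
\end{array}
\end{equation}

\smallskip
\textit{Step 4. Attaching the light bands to heavy ones.} By \eqref{ELL},
\[
\Phi(\sigma)\le C\sum_{k\text{ heavy}}\frac{m_k\sigma^2}{\sigma^2+t_k^2}
+CM\e\,\Phi(\sigma).
\]
Since $M\e\to0$, the last term can be absorbed. In each octave which contains
points $t_k$ with $k$ heavy, choose one such $k$ with the largest $m_k$. The
chosen indices form a nonempty set $\cK$ with at most $Q$ members, and
\begin{equation}\label{HOST}
\Phi(\omega)\lesssim M\Phi_0(\omega),\qquad
\Phi_0(\omega):=\sum_{j\in\cK}\frac{m_jx}{x+t_j^2}.
\end{equation}
The functions
\[
v_j=\frac{m_jx}{(x+t_j^2)\,\Phi_0},\qquad j\in\cK,
\]
are densities of degree at most $Q$ with sum $1$.

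If $k$ is long, split $\nu_k$ into the parts $v_j\nu_k$, $j\in\cK$, and
attach $v_j\nu_k$ to $j$. By \eqref{LIGHT} and \eqref{HOST},
\[
\|v_j\nu_k\|_{t_j}=m_j\int\frac{d\nu_k}{\Phi_0}\lesssim\e Mm_j .
\]
If $k$ is short and light, choose $j\in\cK$ with $v_j(t_k)\ge1/Q$ and attach
the whole of $\nu_k$ to $j$. Then
\[
\|\nu_k\|_{t_j}\le(1+t_j^2/t_k^2)\,\|\nu_k\|_{t_k}
\lesssim\frac{\e Mm_j}{v_j(t_k)}\le\e MQm_j .
\]
Altogether $O(M+nQ)$ measures have been attached, and at most $M$ of them to
any one index.

\smallskip
\textit{Step 5. The summands.} If nothing is attached to a heavy index $k$,
take $\nu_k$ as a summand. If measures $\pi_1,\dots,\pi_g$ are attached to
$j\in\cK$, take the $g$ summands
\[
g^{-1}\nu_j+\pi_l=g^{-1}\nu_j'+(g^{-1}\nu_j''+\pi_l),\qquad l=1,\dots,g.
\]
The summands add up to $\mu$, and there are $O((n\log n)^2)$ of them. Each is
the measure of a density which vanishes at $0$ and $\infty$ and has degree at
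most
\[
5n+Q+O(\log^3n)\le d .
\]
The measure $g^{-1}\nu_j'$ has mass $m_j/g$ and is carried by
$[t_je^{-2\delta},t_je^{\delta}]$. Since $g\le M$,
\[
\|g^{-1}\nu_j''+\pi_l\|_{t_j}\lesssim(n^{-3}+\e M^2Q)\,\frac{m_j}g
\lesssim\frac{\log^5n}{n^3}\cdot\frac{m_j}g .
\]
As $\delta^2\gtrsim(n\log n)^{-2}$, the left-hand side is at most
$\delta^2m_j/g$ for large $n$. The summands of the first kind satisfy the
corresponding estimate by \eqref{LIGHT}.

By Proposition \ref{NARROW}, the impedance of every summand is realizable
with $O(d^2)=O((n\log n)^2)$ elements. The series connection of these
networks realizes $Z_*$ with $O((n\log n)^4)$ elements. Adding in series the
network of Step 1, we obtain $Z$.
\end{proof}

\begin{remark}
The positive real functions of degree $n$ contain an open family depending on
$2n+1$ real parameters, so that $\cE_n\ge2n+1$. We do not determine the exact
order of $\cE_n$ between this bound and that of Theorem \ref{MAIN}. The
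networks given by Proposition \ref{SIGN} are in general not series-parallel,
and we do not know whether a polynomial bound holds for series-parallel
networks.
\end{remark}

\begin{remark}
By the force--current analogy \cite{Sm}, Theorem \ref{MAIN} also shows that
every positive real mechanical admittance of degree $n$ is realizable by
$O((n\log n)^4)$ springs, dampers and inerters, without levers.
\end{remark}

\end{document}
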